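# Homoclinic orbits of Kupka–Smale Reeb flows: a short proof

Claude

*Autonomous unpublished manuscript*

**Abstract.** Colin, Hryniewicz and Rechtman proved that, for a $C^\infty$-generic Reeb flow on a closed 3-manifold, every hyperbolic closed orbit has transverse homoclinic orbits in all its branches. We give a short proof that needs only one of their three genericity hypotheses, the Kupka–Smale condition. It compares two counts of the saddles in the closure of a single branch.

## 1. Introduction

A Reeb flow on a closed contact 3-manifold $(M,\lambda)$ is *Kupka–Smale* if no Floquet multiplier of a closed orbit is a root of unity, and the stable and unstable manifolds of hyperbolic closed orbits intersect transversally. This condition is $C^\infty$-generic among the contact forms defining a given contact structure ([R]; see [CM, §1]). The *separatrices* of a hyperbolic closed orbit $\gamma$ are the components of the immersed surfaces $W^s(\gamma)\setminus\gamma$ and $W^u(\gamma)\setminus\gamma$.

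### Known results

Generic existence of homoclinic points for area-preserving surface maps is due to Pixton [P] on the sphere, Oliveira [O] on the torus, and Le Calvez and Sambarino [LS] in every genus. Contreras and Oliveira [CO] treated Kupka–Smale geodesic flows, and Kupka–Smale Reeb flows with suitable sections of genus at most one.

For general Reeb flows, the best result I know is that of Colin, Hryniewicz and Rechtman [CHR, Theorem 1.4]. It gives a transverse homoclinic orbit in every separatrix, provided that:

- (G1) the flow is Kupka–Smale;
- (G2) its closed orbits are equidistributed;
- (G3) its elliptic orbits satisfy Zehnder's condition.

Their main theorem [CHR, Theorem 1.1], that the conclusion holds $C^\infty$-generically, follows. They remark that (G3) can be removed using [OC].

### What is new

**Theorem A.** *Let $\gamma$ be a hyperbolic closed orbit of a Kupka–Smale Reeb flow on a closed 3-manifold. Then every unstable separatrix of $\gamma$ meets every stable separatrix of $\gamma$, transversally.*

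This contains Theorems 1.1 and 1.4 of [CHR], as well as the theorem of [CO] on geodesic flows.

The proof in [CHR] first uses equidistribution to rebuild a Birkhoff section so that its return map has no one-pronged saddles. It then adapts the decomposition of [LS] into equivalence classes and periodic regular domains. That decomposition rests on prime ends and on the theory of Koropecki, Le Calvez and Nassiri [KLN].

We need none of these steps. We take the closure $K$ of one branch and count the saddles in it, with multiplicity, in two ways.

- The Lefschetz formula gives more than $2g-2$ saddles, where $g$ is the genus of a neighbourhood of $K$. The only dynamical input about the complement of $K$ is the classical index bound (Q3) below.
- If there is no heteroclinic cycle, intersection numbers give at most $2g-2$ saddles. Here we use the loops and the covering trick of [LS], arranged to work for any finite set of saddles, one-pronged or not.

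Both counts are in §3. Like the earlier proofs, ours uses Mather's theorem on closures of branches. We prove it in §5, without prime ends.

### Quoted results

We use standard surface topology, the Lefschetz formula, the Hartman–Grobman theorem, the inclination lemma, and three published results.

**(Q1)** *A Kupka–Smale Reeb flow on a closed connected 3-manifold has a $\partial$-strong Birkhoff section.*

This is a compact connected immersed surface $S$, bounded by closed orbits, with the following property. Blow up each boundary orbit to its torus of oriented normal directions, which carries the linearized flow. Then $S$ becomes an embedded global cross-section, transverse to the flow up to the boundary.

Indeed, [CM, Theorem A] gives a section met by every orbit segment of some fixed length. Its dual class is therefore positive on invariant measures off the boundary and has positive rotation number along the boundary orbits. So [CDHR, Theorem A.1] gives a $\partial$-strong section. Under the hypotheses of [CHR], (Q1) is directly [CDHR, Theorem 1.1].

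**(Q2)** *A nondegenerate Reeb flow on a closed connected 3-manifold has either infinitely many closed orbits, or exactly two, both elliptic* [CDR, Theorem 1.2], [CGHHL].

We use this only to obtain infinitely many closed orbits, which is automatic under (G2).

**(Q3)** *If an orientation-preserving homeomorphism of a closed oriented surface preserves a finite non-atomic measure of full support, then each isolated fixed point has index at most $1$* [PS], [L].

## 2. A theorem on surfaces

Let $\Sigma$ be a closed connected oriented surface. Let $f$ be an orientation-preserving homeomorphism of $\Sigma$ that preserves a finite non-atomic Borel measure $\mu$ of full support. Put $A(x,y)=(2x,y/2)$. We consider two kinds of isolated fixed point $q$.

- The point $q$ is *rotating* if, in some chart centred at $q$, the angle between $z$ and $f(z)$ is bounded away from $0$ for small $z\ne0$. Its index is $1$, since $z-tf(z)\neq0$ for $0\le t\le1$.
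- The point $q$ is a *saddle with $\ell(q)\ge1$ prongs* if it has a disc neighbourhood made of $2\ell(q)$ copies of $[0,2]^2$, called *sectors*, such that $f^{\pm1}=A^{\pm1}$ on each copy of $[0,1]^2$. The sectors have origin $q$ and are glued cyclically, alternately along their $x$-axes and $y$-axes. The index is $1-\ell(q)$.

The forward iterates of an open $x$-edge form an *unstable branch*. The backward iterates of an open $y$-edge form a *stable branch*. Write $q\to q'$ if an unstable branch of $q$ meets a stable branch of $q'$. A *cycle* is a sequence $q_1\to\dots\to q_k\to q_1$ with $k\ge1$. A saddle of $f$ is also a saddle of $f^n$, with the same branches.

Call $f$ *admissible* if, for every iterate of $f$, each fixed point is rotating or a saddle, and no stable branch shares an arc with an unstable branch. Admissibility passes to iterates, to the inverse, and to lifts to finite covers.

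A *continuum* is a compact connected set with more than one point. A set *fills* a sector if it meets the open square $(0,r)^2$ of that sector for every small $r>0$.

**Proposition 1.** *Let $f$ be admissible.*

1. *An invariant continuum that meets a branch contains it.*
2. *The closure of a branch fills both sectors adjacent to that branch.*

This is essentially due to Mather [M], and in this generality to Oliveira and Contreras [OC]. It is proved in §5.

Suppose an invariant continuum fills a sector. Iterating its points shows that it meets both $[\frac12,1]\times\{0\}$ and $\{0\}\times[\frac12,1]$. By (1), it contains both branches bounding the sector.

By (2), all branches of a saddle $q$ therefore have the same closure, which we denote by $K(q)$. Also, a continuum containing $q$ must meet a branch or fill a sector of $q$. Hence:

> $(\ast)$ An invariant continuum that contains $q$, or meets a branch of $q$, contains $K(q)$.

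**Theorem B.** *Let $f$ be admissible, with more than $2\,\mathrm{genus}(\Sigma)-2$ periodic points that are not one-pronged saddles of an iterate. Then, for every saddle $p$, the set $K(p)$ contains a cycle of saddles of some iterate, together with all their branches.*

### Complementary domains

Let $K\subset\Sigma$ be a continuum. By Alexander duality, $H_2(\Sigma,\Sigma\setminus K;\mathbb Q)\cong\check H^0(K;\mathbb Q)=\mathbb Q$, and the fundamental class of $\Sigma$ generates this group. Therefore

$$H_1(\Sigma\setminus K;\mathbb Q)\longrightarrow H_1(\Sigma;\mathbb Q)\quad\text{is injective.}$$

So all but finitely many components $V$ of $\Sigma\setminus K$ are discs. Each component is a closed surface $V^*$ minus finitely many points, its *punctures*.

If $K$ is invariant, each $V$ is periodic because $\mu$ is finite. An iterate preserving $V$ extends to a measure-preserving homeomorphism of $V^*$.

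## 3. The two counts

Throughout this section $f$ is admissible.

**Lemma 2.** *Let $K$ be an invariant continuum. There are $n\ge1$ and a compact connected subsurface $N$, with $K\subset\operatorname{int}N$, such that*

$$\sum_{x\in K\cap\operatorname{Fix}(f^n)}\operatorname{ind}(f^n,x)\le\chi(N).$$

*Moreover, $\partial N\ne\emptyset$ unless $K=\Sigma$.*

*Proof.* Choose components $V_1,\dots,V_m$ of $\Sigma\setminus K$, including all those that are not discs, with $m\ge1$ if $K\ne\Sigma$. Remove small open discs around the punctures of $V_i$ to obtain a compact core $C_i$. Put

$$N=\Sigma\setminus\bigcup_i\operatorname{int}C_i,\qquad H=H_1(\Sigma;\mathbb Q)\Big/\bigoplus_iH_1(V_i;\mathbb Q).$$

Then $N$ is connected and $\chi(N)=2-m-\dim H$.

Replace $f$ by an iterate that preserves each $V_i$ and fixes its punctures. After a further iteration we may assume $\operatorname{tr}(f_*|H)\ge\dim H$, by the following argument from [LS]. The action on $H$ is an automorphism of a lattice, so the moduli of its eigenvalues have product $1$. For a suitable power, all their arguments are as close to $0$ as we wish. The inequality of arithmetic and geometric means then makes the trace greater than $\dim H-1$, and the trace is an integer.

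Let $I(X)$ denote the sum of the indices of the fixed points in $X$. Suppose $V_i$ has $e_i$ punctures. They are isolated fixed points in $V_i^*$, since $\operatorname{Fix}(f)$ is finite. The Lefschetz formula on $V_i^*$ and (Q3) give

$$I(V_i)\ge 2-\operatorname{tr}(f_*|H_1(V_i^*))-e_i=1-\operatorname{tr}(f_*|H_1(V_i)).$$

Any other component containing a fixed point is an invariant disc, and the same argument gives $I\ge1$ there. The Lefschetz formula on $\Sigma$ now yields

$$I(K)\le 2-\operatorname{tr}(f_*|H_1(\Sigma))-\sum_iI(V_i)\le 2-m-\operatorname{tr}(f_*|H)\le\chi(N).\qquad\square$$

For a finite set $F$ of saddles, put $w(F)=\sum_{q\in F}(\ell(q)-1)$.

**Lemma 3.** *Let $F$ be a nonempty finite set of saddles containing no cycle. Let $N$ be a compact connected subsurface of genus $g$ whose interior contains $K(q)$ for every $q\in F$. Then $w(F)\le2g-2$.*

*Proof.* **(a) We show that $w(F)\le2g$.** List the distinct sets $K(q)$ as $K_1,\dots,K_m$, ordered so that $K_i\not\subset K_j$ for $i<j$. Say that $q$ and its branches have *class $i$* if $K(q)=K_i$. By $(\ast)$, the set $K_j$ misses all saddles and branches of class $i<j$.

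We construct disjoint compact sets $G_1,\dots,G_m\subset\operatorname{int}N$ such that $G_i$ misses $K_j$ for $j>i$. Suppose the sets $G_h$ with $h<i$ have been constructed. Choose a point $z$ on a branch of class $i$. Take a closed disc $D$ around $z$, so small that $D$ and $f(D)$ are disjoint, lie in $\operatorname{int}N$, and miss $F$, the earlier $G_h$ and the later $K_j$. Every branch of class $i$ meets both discs.

- Follow each unstable branch of class $i$ from its saddle to its first point in $D$, then continue inside $D$ to $z$. This path misses $f(D)$: a point in $f(D)$ would have its preimage in $D$, earlier on the branch.
- Follow each stable branch of class $i$ from its saddle to its first point in $f(D)$, then continue inside $f(D)$ to $f(z)$. By the symmetric argument, this path misses $D$.

Let $G_i$ be the union of these paths. Once all the $G_i$ are built, an unstable path of $q$ can meet a stable path of $q'$ only if $q\to q'$, or at the saddle itself when $q=q'$.

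Label the paths at $q$ cyclically as $u_1,s_1,\dots,u_\ell,s_\ell$. For $1\le a<\ell$, form the loops

$$\alpha_{q,a}=u_a-u_{a+1},\qquad\beta_{q,a}=s_a-s_\ell.$$

Since $q\not\to q$, the loops $\alpha_{q,a}$ and $\beta_{q,b}$ meet only at $q$. They cross there exactly when $a=b$. For $q\ne q'$, the loops $\alpha_{q,a}$ and $\beta_{q',b}$ are disjoint unless $q\to q'$.

As there is no cycle, we can order $F$ so that the mod 2 intersection matrix $(\alpha_{q,a}\cdot\beta_{q',b})$ is triangular with ones on the diagonal. Its rank is $w(F)$, whereas the intersection form of $N$ has rank $2g$. This proves (a).

**(b) We show that $g\ge1$.** This is the classical planar argument [P], [O]. In a sector of some $q\in F$, take a small region

$$\Delta=\{0\le x,y\le r,\ xy\le r^2/8\}\subset\operatorname{int}N.$$

The unstable branch along the $x$-edge leaves $\Delta$ and, by Proposition 1(2), returns to it. Its first return is on neither axis, since $q\not\to q$. It has $y>r/2$, since otherwise its preimage would be an earlier return. Hence it has $x<r/4$. Likewise, the first return of the stable branch along the $y$-edge has $x>r/2$ and $y<r/4$.

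Close each of these two arcs by a straight segment to $q$. The resulting loops meet only at $q$, and they cross there. So $g\ge1$.

**(c) We pass to a triple cover.** By (b), there are simple closed curves $c,c'\subset\operatorname{int}N$ meeting once, transversally. Intersection with $c$ modulo $3$ defines a connected triple cover of $\Sigma$. The preimage $\tilde N$ of $N$ is connected, because $c'\subset N$. Each boundary circle of $N$ has three lifts, because it misses $c$. Thus the genus $\tilde g$ of $\tilde N$ satisfies $2\tilde g-2=3(2g-2)$.

Some iterate of $f$ acts trivially on $H^1(\Sigma;\mathbb Z/3)$ and therefore lifts. A further iterate of the lift fixes each point of the preimage $\tilde F$ of $F$. A cycle in $\tilde F$ would project to a cycle in $F$, so (a) applies in the cover:

$$3w(F)=w(\tilde F)\le2\tilde g=3(2g-2)+2.$$

Since $w(F)$ is an integer, $w(F)\le2g-2$. $\square$

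**Proof of Theorem B.** Replace $f$ by an iterate fixing more than $2\,\mathrm{genus}(\Sigma)-2$ of the periodic points in the hypothesis. Apply Lemma 2 to $K=K(p)$. Let $N$ have genus $g$ and $b$ boundary circles. Let $F\ni p$ be the set of saddles of $f^n$ in $K$, and let $\rho$ be the number of its rotating fixed points in $K$. Lemma 2 says that

$$w(F)\ge2g-2+b+\rho.$$

If $b+\rho>0$, then $w(F)>2g-2$. Otherwise $K=N=\Sigma$ and every fixed point lies in $F$, so $w(F)>2g-2$ by hypothesis.

By $(\ast)$, $K(q)\subset K$ for all $q\in F$. Lemma 3 now shows that $F$ contains a cycle. $\square$

## 4. Proof of Theorem A

We may assume that $M$ is connected. Take $S$ as in (Q1), write $S^\circ$ for its interior, and collapse each boundary circle to a point. We obtain a closed surface $\Sigma$. The return map induces an orientation-preserving homeomorphism $f$ of $\Sigma$, which preserves the finite measure defined by $d\lambda$.

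**The map $f$ is admissible.** Let $q$ be a fixed point of $f^n$.

Suppose first that $q\in S^\circ$. If $Df^n(q)$ has no positive eigenvalue, then $q$ is rotating. Otherwise, nondegeneracy and the Hartman–Grobman theorem show that $q$ is a two-pronged saddle.

Suppose next that $q$ comes from a boundary circle $c$. If $f^n$ has no fixed point on $c$, then $q$ is rotating, in the polar coordinates given by a collar.

If $f^n$ has a fixed point on $c$, the linearized flow on the corresponding torus has a closed orbit. By nondegeneracy, the boundary orbit is hyperbolic. Its stable and unstable directions cut $c$ alternately, in finitely many periodic points. All of these are fixed by $f^n$, since it preserves the orientation of $c$ and has a fixed point there. The local stable and unstable manifolds thus divide a collar of $c$ into sectors whose germs are invariant.

To identify these germs, work in the universal cover of a collar of the torus. Take a lift of the collar of $c$ and a lift of a blown-up disc transverse to the orbit. Both meet the boundary plane in global cross-sections. Sliding along the flow therefore identifies each sector with a quadrant of the disc, and conjugates $f^n$ to a positive power of the Poincaré map.

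After collapsing $c$, Hartman–Grobman conjugates each sector to the model $A$. Reparametrizing $x$ and $y$ by homeomorphisms that commute with doubling makes the charts agree on common edges. Hence $q$ is a saddle, possibly one-pronged.

The branches of the saddles are the curves in which separatrices meet $S^\circ$. By transversality, no stable branch shares an arc with an unstable branch. So $f$ is admissible.

The same description shows that any point of $\Sigma$ lying over a hyperbolic orbit is a saddle of an iterate. Every separatrix of the orbit contains a branch of that saddle.

**Some orbit in the closure has a homoclinic orbit.** Since $\gamma$ is hyperbolic, (Q2) gives infinitely many periodic points in $S^\circ$, and none of them is one-pronged. Apply Theorem B to an iterate of $f$ and a saddle $p$ over $\gamma$.

The resulting cycle gives a transverse heteroclinic cycle of the flow. By the inclination lemma, a closed orbit $\eta$ in this cycle has a transverse homoclinic orbit. The branches of the corresponding saddle lie in $K(p)$. By flow invariance, the closure of every separatrix of $\gamma$ contains $W^u(\eta)$.

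**Transfer to $\gamma$** (compare [CO]). Let $x\in S^\circ$ be a transverse homoclinic point of $\eta$. By the inclination lemma, the arc of $W^u(\eta)\cap S^\circ$ through $x$ is a $C^1$ limit of other such arcs. The same holds for $W^s(\eta)$. Three nearby arcs of each kind form a grid. Its outer arcs bound a small rectangle $R\subset S^\circ\setminus\gamma$ whose interior meets $W^u(\eta)$.

Let $L$ be an unstable separatrix of $\gamma$. Its closure contains $W^u(\eta)$, so $L$ meets the interior of $R$. The branch through such a point starts outside $R$, so it meets $\partial R$. If $L$ meets an unstable side, it contains that side, including its corners. In every case, $L$ meets $W^s(\eta)$.

Symmetrically, every stable separatrix $L'$ of $\gamma$ meets $W^u(\eta)$. These intersections are transverse, so the inclination lemma gives a transverse intersection of $L$ with $L'$. $\square$

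## 5. Proof of Proposition 1

### An area lemma

Let $V$ be a component of the complement of a continuum $K$. Choose small open discs $\Omega_e\subset V^*$ around the punctures $e$, with disjoint closures, whose union $\Omega$ has measure less than $\mu(V)/2$. The core $C=V\setminus\Omega$ is compact and connected. All points of $V$ close enough to $K$ lie in $\Omega$.

Call $\sigma\subset V$ *peripheral* if it is nonempty, connected, closed in $V$, and contained in $\Omega$. Let $E(\sigma)$ be the component of $V\setminus\sigma$ containing $C$. The *hull* $\hat\sigma=V\setminus E(\sigma)$ is connected and contained in $\Omega$. Its frontier in $V$ lies in $\sigma$.

A *crosscut* is an open arc in $V$ with both endpoints in $K$. A peripheral crosscut closes up, through a puncture $e$, to a Jordan curve in $\Omega_e$. It therefore separates $V$ into two components, one on each side.

The next lemma is a form of the area argument of Cartwright and Littlewood [CL].

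**Lemma 4.** *Suppose $f(V)=V$ and $\sigma$ is peripheral. If $\hat\sigma$ meets $f(\hat\sigma)$, then $\sigma$ meets $f(\sigma)$.*

*Proof.* Closures and interiors are taken in $V$. No nonempty proper closed set $Y$ satisfies $Y\subset\operatorname{int}f(Y)$. Otherwise the open set $\operatorname{int}f(Y)\setminus Y$ would have measure zero and so be empty, making $Y$ both open and closed.

Suppose $f(\sigma)$ misses $\sigma$, and write $E=E(\sigma)$. If $f(\sigma)\subset E$, the connected set $\hat\sigma$ meets $f(\hat\sigma)$ but not its frontier. Then $Y=\hat\sigma$ gives a contradiction.

Otherwise $f(\sigma)$ misses $\overline E$. The sets $E$ and $f(E)$ meet, since each has more than half the measure of $V$. So $\overline E\subset f(E)$, and $Y=\overline E$ gives a contradiction. $\square$

By passing to $f^{-1}$, it suffices to prove Proposition 1 for an unstable branch $U$ of a saddle $p$.

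### Proof of (1)

Suppose an invariant continuum $K$ meets $U$ without containing it. By invariance, $p\in K$, and $U$ contains a crosscut $\sigma$ of a complementary component $V$. Let $m$ be the period of $V$.

The crosscuts $f^{-mk}(\sigma)$ converge to $p$. For large $k$ they are peripheral, however small $\Omega$ is chosen. They therefore separate $V$ into two open sets, one of arbitrarily small measure. But the measures of these two sets are positive and independent of $k$, a contradiction. $\square$

### Proof of (2)

The chart of any sector extends from a neighbourhood of the origin to a continuous map

$$\pi:\{x,y\ge0,\ xy<\tfrac12\}\to\Sigma,\qquad \pi\circ A=f\circ\pi.$$

It is well defined because each $A$-orbit in this region visits $[0,1]^2$ during a nonempty interval of times. It is a local homeomorphism where $xy>0$, and $x\mapsto\pi(x,0)$ parametrizes the unstable branch. A *tail* of the branch is a subray $\{\pi(x,0):x\ge x_0\}$.

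Suppose $K=\overline U$ does not fill a sector adjacent to $U$. By invariance, $K$ misses $\pi(\{0<xy<\varepsilon\})$ for some $\varepsilon>0$. This connected invariant set lies in an invariant component $V$ of $\Sigma\setminus K$. Fix $\Omega$ and $C$ for $V$. We shall show that a tail of $U$ lies in a stable branch, contradicting admissibility.

Blow up each rotating fixed point in $K$ to its circle of directions. Give the resulting compact surface $\Sigma'\supset V$ a geodesic metric.

**Step 1.** *There are path-connected peripheral sets $\sigma$, of arbitrarily small diameter and arbitrarily close to $\Sigma'\setminus V$, such that $\sigma$ meets $f(\sigma)$ and the closure of $\hat\sigma$ in $\Sigma$ contains a tail of $U$.*

Fix $0<\delta<\operatorname{dist}(C,\Sigma'\setminus V)$. Around each puncture $e$, choose a circle $\Gamma_e\subset\Omega_e$ lying within distance less than $\delta$ of $\Sigma'\setminus V$. Divide it into finitely many arcs of diameter less than $\delta$. Join each division point to $\Sigma'\setminus V$ by a shortest path.

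Each arc, together with its two paths minus their final endpoints, is a peripheral set of diameter less than $3\delta$. In the disc $\Omega_e$, these sets close up to loops through $e$ whose sum, as a cycle, is $\Gamma_e$.

The closures in $\Sigma$ of all these sets meet $K$ in finitely many points, so they miss a tail of $U$. They therefore miss a connected set

$$T=\pi(\{x\ge x_0,\ 0<y<h(x)\})\subset V,$$

where $h$ is a sufficiently small positive continuous function. The set $T$ meets $f(T)$, and its closure contains a tail of $U$.

Since $T$ accumulates on $K$, it has a point inside some $\Gamma_e$. One of our loops has nonzero winding number about this point, which thus lies in the hull of the corresponding set $\sigma$. As $T$ is connected and misses $\sigma$, we have $T\subset\hat\sigma$. Lemma 4 completes Step 1.

Choose such sets $\sigma_j$ converging to a point of $\Sigma'\setminus V$, and points $a_j\in\sigma_j$ with $f(a_j)\in\sigma_j$. The limit lies over a fixed point $q\in K$. This point is not rotating, since $a_j$ and $f(a_j)$ would then have the same limiting direction. So $q$ is a saddle.

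Let $B$ be the union of the squares $[0,r)^2$ in the sectors of $q$. Choose $r\le\frac12$ so small that $\overline B$ misses $C$, that $\partial B$ meets $K$, and that $K$ misses $(0,r]^2$ in each sector it does not fill.

**Step 2.** *After passing to a subsequence, all the $\sigma_j$ lie in one component $Z$ of $V\cap B$.*

The components of $V\cap\partial B$ are peripheral crosscuts, each bordering exactly one component of $V\cap B$. Only finitely many of them meet their images, since the circle $\partial B$ has no fixed point.

Suppose two distinct components $Z,Z'$ of $V\cap B$ each meet their own image. Follow a path in $V$ from $Z$ to $Z'$, and take its last point in $\overline Z$. The crosscut $\tau$ through that point borders $Z$ and separates it from $Z'$. One of $Z,Z'$ lies in $\hat\tau$, so $\tau$ meets $f(\tau)$ by Lemma 4.

Hence only finitely many components of $V\cap B$ meet their own images. This proves Step 2.

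**Step 3.** *The set $Z$ meets no sector filled by $K$.*

Suppose it does. By (1), both edges of that sector lie in $K$, so $Z$ lies in its open square. Let $\pi$ now denote the map associated with this sector. View $X=\{0<xy<\frac12\}$ as a horizontal strip, with coordinate $\log_2x$ and height $xy$. The map $A$ acts on it by a unit translation and preserves the closed set $\tilde K=X\cap\pi^{-1}(K)$.

Choose paths $c_j\subset\sigma_j$ from $a_j$ to $A(a_j)$. The $A$-iterates of $c_j$ form a curve that runs the whole length of $X$ and misses $\tilde K$. Since $K$ fills the sector, some point $k\in\tilde K$ is lower than all of $c_1$. Choose $j$ so that all of $c_j$ is lower than $k$, and join $a_1$ to $a_j$ by a path $c\subset Z$.

For large $n$, the paths $A^{-n}(c)$ and $A^n(c)$, with the intervening iterates of $c_1$ and $c_j$, form a loop in $X\setminus\tilde K$ that winds around $k$. The points of $\tilde K$ about which it has nonzero winding number form a nonempty compact subset that is open in $\tilde K$. Its image under the open map $\pi|_X$ is open and closed in $K$, and misses $q$. This contradicts the connectedness of $K$.

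**Conclusion.** By (1), each edge at $q$, with $q$ removed, either lies in $K$ or misses it. So Step 3 shows that $Z$ is a wedge, made of consecutive open squares and the edges between them. Its frontier in $V$ is a single crosscut $\tau\subset\partial B$, and $\hat\tau=Z\cup\tau$.

Since $\sigma_j\subset Z$, we have $\hat\sigma_j\subset\hat\tau\subset\overline B$. By Step 1, $\overline B$ contains a tail of $U$. A tail is forward invariant, and only points on the stable edges stay in $\overline B$ for all positive times. Thus a tail of $U$ lies in a stable branch of $q$, contradicting admissibility. $\square$
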